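\documentclass[leqno,12pt]{scrartcl}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\wt}{\widetilde}
\newcommand{\otimesM}{\stackrel{M}{\otimes}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sel}{Sel}
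\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\inv}{inv}
\def\sn{\smallskip\noindent}

\title{A local-global principle for Milnor $K$-groups attached to elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a local-global principle for the Milnor $K$-group attached to elliptic curves over a totally real field, and determine the image of the Galois symbol map, under some conditions on the curves and the prime. The symbols are built from Heegner points, and no Tate--Shafarevich group is assumed finite. This gives unconditional cases of the conjecture of Colliot-Th\'el\`ene, Sansuc, Kato and Saito on $0$-cycles, for products of elliptic curves and for Kummer surfaces.
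\end{abstract}

\section{Introduction}

To elliptic curves $E_1,\dots,E_r$ over a field $k$, Kato and Somekawa \cite{Som90} attach a Milnor type $K$-group $K(k;E_1,\dots,E_r)$. It is generated by symbols $\{a_1,\dots,a_r\}_{F/k}$, with $F/k$ finite and $a_i\in E_i(F)$ (Def.~\ref{def:M}). Over a $p$-adic field it has been computed modulo $p^n$ in many cases by means of the Galois symbol map (\cite{RS00}, \cite{Hir16}), although that map can have a kernel \cite{Hir26}.

Over a number field, one expects global symbols to reach all these local groups, subject only to the reciprocity law for the Brauer group (Conj.~\ref{conj:E}). The difficulty is to find points with prescribed local behaviour on two curves over \emph{the same} number field. In this note we obtain such points from Heegner points.

Let $k$ be totally real and $p$ a prime. We call a pair $(E_1,E_2)$ \emph{admissible at $p$} if it satisfies the following conditions.
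\begin{itemize}
\item[(A1)] The curves have no complex multiplication. They are modular over every totally real extension of $k$ which is linearly disjoint from some fixed finite extension $k_0/k$. Either $[k:\Q]$ is odd or neither $j$-invariant is integral.
\item[(A2)] The modules $E_1[p]$ and $E_2[p]$ are absolutely irreducible. If they are isomorphic, then over some finite extension $L$ of a non-archimedean completion of $k$, the groups $E_1(L)$ and $E_2(L)$ have different Kummer images in $H^1(L,E_1[p])\simeq H^1(L,E_2[p])$.
\item[(A3)] If $p=2$, then $E_1[2]\not\simeq E_2[2]$, the curves have no common place of bad reduction, and at each real place $v$ one of the groups $E_i(k_v)$ is connected.
\end{itemize}
The modularity in (A1) is known for curves coming from $\Q$ \cite{Die15}, and for curves with $E[l]$ absolutely irreducible over $k(\mu_l)$ for some $l\in\{3,5,7\}$ \cite{FLS15}. Thus for $k=\Q$, (A1) only excludes complex multiplication. The second part of (A2) holds if exactly one of the two $j$-invariants has a pole at some place $v\nmid p$, since over a large $L$ exactly one Kummer image then contains a ramified class.

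Let $e\ge 0$ be maximal with $E_1[p^e]\simeq E_2[p^e]$, and write $G^\wedge=\varprojlim G/p^n$.

\begin{theorem}[Thm.~\ref{thm:WA}, Thm.~\ref{thm:image}, Prop.~\ref{prop:three}]\label{thm:main}
Let $E_1,\dots,E_r$ be elliptic curves over a totally real field $k$, with $(E_1,E_2)$ admissible at $p$.

\sn
$\mathrm{(i)}$ If $r\ge3$, then $K(k;E_1,\dots,E_r)^\wedge\to\bigoplus_vK(k_v;E_1,\dots,E_r)^\wedge$ is surjective.

\sn
$\mathrm{(ii)}$ With the reciprocity map $\rho$ of \eqref{eq:rho}, the following sequence is exact:
\[
K(k;E_1,E_2)^\wedge\longrightarrow\bigoplus_vK(k_v;E_1,E_2)^\wedge\stackrel{\rho}{\longrightarrow}\Z/p^e .
\]

\sn
$\mathrm{(iii)}$ Let $p$ be odd, and let $S$ be a finite set of finite places containing those above $p$ and those of bad reduction. The image of the Galois symbol map on the Mackey product
\[
h:(E_1\otimesM E_2)(k)^\wedge\to H^2(\cO_k[1/S],T_pE_1\otimes T_pE_2)
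\]
consists of the classes which lie in the image of the local Galois symbol map at every $v\in S$.
\end{theorem}

Nothing is assumed about the reduction at odd $p$, the ranks, or the Tate--Shafarevich groups. The published unconditional results for products of elliptic curves that we know of concern primes at which the local groups vanish, or special primes for curves with complex multiplication (see the list after Conj.~\ref{conj:E}). In terms of $0$-cycles we obtain the following.

\begin{corollary}\label{cor:Chow}
Let $X=E_1\times\dots\times E_r$, and suppose that each pair $(E_i,E_j)$, $i\ne j$, is admissible at $p$.

\sn
$\mathrm{(i)}$ The sequence of Conjecture~\ref{conj:E} is exact at $p$ if $\CH_0$ is replaced by the Albanese kernel. It is exact for $\CH_0$ itself if the curves $E_i/k$ have finite Tate--Shafarevich groups.

\sn
$\mathrm{(ii)}$ If $p$ is odd, Conjecture~\ref{conj:E} holds at $p$ for the Kummer surface of $E_1\times E_2$.
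\end{corollary}

\begin{corollary}\label{cor:Q}
Let $E_1,\dots,E_r$ be semistable elliptic curves over $\Q$ of analytic rank at most $1$, with pairwise coprime conductors and no rational isogeny of prime degree. If at most one has positive discriminant, then Conjecture~\ref{conj:E} holds for $E_1\times\dots\times E_r$ at every prime.
\end{corollary}

The method has several ancestors. Shrinking Selmer groups around prescribed classes is the idea of Swinnerton-Dyer's method \cite{SSD05}, where the finiteness of Tate--Shafarevich groups then supplies points. The auxiliary primes and the transverse condition come from \cite{Kol90}, \cite{MR04} and \cite{How04}. The use of two primes found by pigeonhole is taken from \cite{KLR05}. Heegner points high in an anticyclotomic tower are compared with Selmer groups in \cite{CW08}. In our argument the prescribed classes never have to come from points. They appear as \emph{leading coefficients} of points in a large cyclic extension, and this suffices for a bilinear problem.

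\sn
{\it Outline of this note.}\
Section~\ref{sec:K} contains the definitions, the conjecture and some elementary lemmas. In Section~\ref{sec:H} we construct cyclic extensions over which both curves have many points. In Section~\ref{sec:Sel} we choose their ramification so that both Selmer groups are cyclic, with prescribed local components. Section~\ref{sec:main} proves the results above.

For an abelian group $G$, we write $G[m]$ and $G/m$ for the kernel and cokernel of multiplication by $m$. The absolute Galois group of a field $F$ is $G_F$, and Kummer maps are denoted by $\delta$.

\section{Somekawa $K$-groups}\label{sec:K}

\begin{definition}\label{def:M}
Let $E_1,\dots,E_r$ be elliptic curves over a field $k$ of characteristic $0$. The \emph{Mackey product} $\cM(k)=(E_1\otimesM\cdots\otimesM E_r)(k)$ is the quotient of $\bigoplus_{F/k\text{ finite}}E_1(F)\otimes\dots\otimes E_r(F)$ by the projection formula
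\[
\{a_1,\dots,N_{F'/F}a_i',\dots,a_r\}_{F/k}=\{a_1,\dots,a_i',\dots,a_r\}_{F'/k}.
\]
The \emph{Somekawa $K$-group} $K(k;E_1,\dots,E_r)$ is the quotient of $\cM(k)$ by the Weil reciprocity relations \cite{Som90}.
\end{definition}

By \cite{RS00}, Cor.~2.4.1, sending a closed point $(a_i)$ with residue field $F$ to the symbols $\{(a_i)_{i\in I}\}_{F/k}$ gives
\begin{equation}\label{eq:RS}
\CH_0(E_1\times\dots\times E_r)\simeq\bigoplus_{I\subset\{1,\dots,r\}}K(k;(E_i)_{i\in I}).
\end{equation}
The terms with $|I|\le1$ are $\Z$ and the $E_i(k)$. The others form the Albanese kernel.

Let $k$ be a number field, $S$ as in Theorem~\ref{thm:main} (iii), and $U=\Spec\cO_k[1/S]$. A symbol over $F$ localizes at $v$ to the sum of the same symbols over the fields $F_w$, $w\mid v$. For $r=2$ put $T=T_pE_1\otimes T_pE_2$. The \emph{Galois symbol map} $h:\cM(k)\to H^2(U,T)$ sends $\{a,b\}_{F/k}$ to the trace of $\delta a\cup\delta b$ along the finite flat map $\Spec\cO_F[1/S]\to U$. It is compatible with the local maps $\cM(k_v)\to H^2(k_v,T)$ given by the same formula.

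\begin{conjecture}[Conjecture (E); \cite{CTS81}, \cite{KS86}, in the form of \cite{Wit12}]\label{conj:E}
Let $X$ be a smooth projective variety over a number field $k$. For each prime $p$ the sequence
\[
\CH_0(X)^\wedge\to\Big(\prod_v\CH_0(X_{k_v})\Big)^\wedge\to\Hom(\Br(X),\Q/\Z)
\]
is exact, where the archimedean factors are taken modulo norms from $\mathbb C$.
\end{conjecture}

The closest earlier results are these.
\begin{itemize}
\item[(a)] \textit{Curves.} The conjecture holds if the Jacobian has finite Tate--Shafarevich group (\cite{Sai89}; see \cite{Wit12}).
\item[(b)] \textit{Fibrations.} It passes from rationally connected fibres over $\mathbb P^1$ to the total space \cite{HW16}.
\item[(c)] \textit{Products of elliptic curves.} For curves with potentially good reduction, Gazaki and Hiranouchi \cite{GH21} show that the local Albanese kernels contribute nothing for infinitely many $p$. Gazaki--Koutsianas \cite{GK} and Wills \cite{Wil} lift local cycles at special primes on some self-products of curves with complex multiplication.
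\item[(d)] \textit{Kummer and related surfaces.} Gazaki and Love \cite{GL} give the first unconditional evidence for $K3$ surfaces. Assuming finiteness of Tate--Shafarevich groups, \cite{CTSS26} proves a Hasse principle for $0$-cycles of degree $1$ on certain surfaces $y^2=f_1(x_1)f_2(x_2)$.
\end{itemize}

From now on $k$ is totally real and $(E_1,E_2)$ is admissible at $p$.

\begin{lemma}\label{lem:alg}
The exponent $e$ is finite. For suitable bases, the image of $\Z_p[G_k]$ in $\End(T_pE_1)\times\End(T_pE_2)$ is $\mathcal R=\{(X_1,X_2)\in M_2(\Z_p)^2: X_1\equiv X_2\bmod p^e\}$.
\end{lemma}
\begin{proof}
Both projections are onto, by Burnside's theorem and Nakayama's lemma. By Goursat's lemma the image is a fibre product over a quotient of $M_2(\Z_p)$. The automorphisms of this quotient are inner, so we may assume that the gluing map is the identity. The quotient is then $M_2(\Z/p^e)$. If $e=\infty$, Faltings' theorem gives an isogeny of degree prime to $p$. This isogeny matches all Kummer images, contrary to (A2).
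\end{proof}

These bases identify $E_1[p^e]$ with $E_2[p^e]$. For $r=2$, the Weil pairing on this module defines
\begin{equation}\label{eq:rho}
\rho:\bigoplus_v\cM(k_v)\to\Z/p^e,\qquad \{a,b\}_{L/k_v}\mapsto\inv_L(\delta a\cup\delta b).
\end{equation}
This is the pairing with a class in $\Br(E_1\times E_2)$, namely the cup product of the two torsors $p^e:E_i\to E_i$. Hence $\rho$ factors through the Somekawa $K$-groups and vanishes on global symbols.

Call a finite extension $L/k_v$ \emph{even} if it is the unramified quadratic extension of a field $L^0\supset k_v$.

\begin{lemma}\label{lem:local}
Let $r\ge2$. For $v\notin S$ we have $\cM(k_v)/p=0$. For $v\in S$ the group $\cM(k_v)/p^n$ is generated by symbols over even extensions.
\end{lemma}
\begin{proof}
Take a symbol $\{a_1,a_2,\dots\}_{L/k_v}$. If $v$ is real, then $E_1(L)$ or $E_2(L)$ is $p$-divisible. If $v\notin S$ is finite, then $a_1$ becomes divisible by $p$ in an unramified extension, from which $a_2$ is a norm. If $v\in S$, then $a_i$ is a norm modulo $p^n$ from the unramified quadratic extension of $L$, provided that $p$ is odd or $E_i$ has good reduction. By (A3) this applies to $i=1$ or $i=2$.
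\end{proof}

\begin{lemma}\label{lem:Nak}
Let $\cZ\subset\cA$ be $p$-adically separated $\Z_p$-modules such that $p^{n-1}$ kills the torsion of $\cA/\cZ$. Let $G\to\cZ$ be a homomorphism. If every homomorphism $\cA\to\Z/p^n$ vanishing on $G$ vanishes on $\cZ$, then $G^\wedge$ maps onto $\cZ$ whenever the map extends to $G^\wedge\to\cZ$.
\end{lemma}
\begin{proof}
We have $\cZ\cap p^n\cA\subset p\cZ$, so each character of $\cZ/p$ extends to $\cA/p^n$. Hence $G\to\cZ/p$ is onto, and we conclude by successive approximation.
\end{proof}

\begin{lemma}\label{lem:fields}
Let $E/k$ be an elliptic curve and $k'/k$ a finite extension. Take finitely many finite extensions $L_\alpha$ of non-archimedean completions of $k$, and points $c_\alpha\in E(L_\alpha)$. There are a totally real extension $F/k$ of odd degree, linearly disjoint from $k'$, distinct places $w_\alpha$ with $F_{w_\alpha}\simeq L_\alpha$ over $k$, and $c\in E(F)$ with $c\equiv c_\alpha\bmod pE(L_\alpha)$ at $w_\alpha$.
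\end{lemma}
\begin{proof}
Move the $c_\alpha$ within their open cosets so that they define distinct closed points with residue fields $L_\alpha$. Let $d$ be large and odd. At each finite place concerned, add rational points to obtain a reduced member of the linear system $|d\cdot O|$. At each real place choose a member consisting of $d$ distinct real points. The incidence variety of $|d\cdot O|$ is geometrically irreducible. So Hilbert's irreducibility theorem with weak approximation \cite{Eke90} gives a member over $k$ which is close to all these and irreducible over $k'$. Take it for $c$, and its residue field for $F$.
\end{proof}

\section{Heegner points}\label{sec:H}

In this section and the next we fix the following data:
\begin{itemize}
\item an integer $n>e$, with $n=1$ if $p=2$;
\item a finite Galois extension $k'/k$, unramified outside $S$, over which $E_1[p^n]$ and $E_2[p^n]$ are rational;
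\item finitely many even extensions $L_\alpha$ of completions $k_v$, $v\in S$.
\end{itemize}

\begin{lemma}\label{lem:setup}
There are a totally real extension $F/k$, a totally imaginary quadratic extension $K/F$, a finite set $S'\supset S$ of places of $k$, a cyclic extension $K'/K$ and points $P_i\in E_i(K')$ with the following properties.

\sn
$\mathrm{(a)}$ The field $K$ is linearly disjoint from $k'$ over $k$. It has distinct places $w_\alpha$ with $K_{w_\alpha}\simeq L_\alpha$, and these split completely in $K'$. The $S'$-class groups of $F$ and $K$ are trivial.

\sn
$\mathrm{(b)}$ The extension $K'/F$ is dihedral, and $[K':K]>1$ is a power of an odd prime $\ell\neq p$ modulo which $p$ has odd order. For some prime $\lambda$ of $F$ not above $S'$, the extension $K'/K$ is totally ramified above $\lambda$ and unramified elsewhere.

\sn
$\mathrm{(c)}$ The point $P_i$ has non-zero component at every faithful character of $\Gal(K'/K)$.

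\sn
$\mathrm{(d)}$ Let $Q$ be a non-empty finite set of primes of $F$, inert in $K$ and outside a fixed finite set. Let $K_\chi/K$ be a cyclic subextension of the ring class field of conductor $\prod_{\q\in Q}\q$, totally ramified at the primes of $Q$. Then $\big(\prod_{\q\in Q}a_\q(E_i)\big)P_i$ is, up to torsion, the trace of a point of $E_i(K'K_\chi)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:fields}, choose $F/k$ of odd degree, linearly disjoint from $k'k_0$, with two marked places of completion $L_\alpha^0$ for each $\alpha$. If $[k:\Q]$ is even, we prescribe further marked places at which both curves are semistable. We take one above a common pole of the $j$-invariants if there is such a pole, and otherwise one above a pole of each. Choose $K/F$ so that the marked places are inert, the other places above $S$ split, and some prime not above $S$ ramifies. Then $K\not\subset Fk'$. Choose $S'$ so as to kill the two class groups.

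Let $\mathfrak N_i$ be the conductor of $E_i/F$. For a ring class character $\theta$ of conductor prime to $\mathfrak N_i$, the sign of $L(E_i/K,\theta,s)$ is $(-1)^{[F:\Q]}\epsilon_{K/F}(\mathfrak N_i)$, where $\epsilon_{K/F}$ is the quadratic character. By our choices it equals $-1$ for $i=1,2$.

The Galois closure of $F(\sqrt p)$ is totally real. So there are infinitely many primes $\ell\equiv3\bmod4$ which split completely in it, and $p$ has odd order modulo each of them. Take one which lies below no place of $S'$ and divides neither the discriminant nor the class number of $K$. Let $\lambda\mid\ell$ be a prime of $F$.

The Galois group of the union of the ring class fields of $\lambda$-power conductor is $G_0\times\Z_\ell$, with $G_0$ finite. The ideals $\mathfrak N_i$, $\lambda$ and the discriminant of $K/F$ are pairwise coprime. In this situation Cornut and Vatsal (\cite{CV07}, Thm.~1.5) prove that, for every large $t$, some ring class character $\theta$ of conductor $\lambda^t$, trivial on $G_0$, satisfies $L'(E_i/K,\theta,1)\ne0$. For a given large $t$, all characters of conductor $\lambda^t$ trivial on $G_0$ cut out the same layer $K'$ of the $\Z_\ell$-extension. Thus one field $K'$ serves for both curves. It satisfies (b) because $\ell$ does not divide the class number. Inert primes other than $\lambda$ split completely in $K'/K$, which gives (a).

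We now use the Gross--Zagier formula in the form of \cite{YZZ13}, Thm.~1.2 and~1.3. As the derivative is non-zero, it provides a Shimura curve over $F$ of some level $V$, a morphism $f$ from it to $E_i$, and a CM point $P$ for $K$ such that $f(P)\in E_i(K^{\mathrm{ab}})$ has non-zero $\theta$-component. Here $f$ lies in the automorphic representation attached to $E_i$, and a finite idele $t$ of $K$ acts by $(tf)(P)=f(P)^{\mathrm{rec}(t)}$. Let $V_1$ be the group of finite ideles of $K$ lying in $V$, and $K_V$ its class field. After shrinking $V$ we have $K_V\supset K'$. Let $P_i$ be the trace of $f(P)$ from $K_V$ to $K'$. The faithful characters are conjugate over $\Q$, so (c) holds.

For (d), exclude the primes at which $V$ is not $\mathrm{GL}_2(\cO_{F,\q})\supset\cO_{K,\q}^\times$. Let $f_Q$ be the translate of $f$ by the matrices $\mathrm{diag}(\varpi_\q,1)$, $\q\in Q$. It is fixed by the subgroup $V_Q\subset V_1$ of ideles lying in $\cO_{F,\q}+\q\cO_{K,\q}$ for all $\q\in Q$. The group $\cO_{K,\q}^\times/(\cO_{F,\q}+\q\cO_{K,\q})^\times$ permutes the $N\q+1$ cosets of the Hecke operator at $\q$ simply transitively. Hence, up to torsion,
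\[
\sum_{t\in V_1/V_Q}f_Q(P)^{\mathrm{rec}(t)}=\Big(\prod_{\q\in Q}a_\q(E_i)\Big)f(P).
\]
The group $V_1/V_Q$ maps onto $\Gal(K_\chi/K)$. The partial sum over the kernel of this map is defined over $K_VK_\chi$, and its trace to $K'K_\chi$ is the required point.
\end{proof}

Fix a faithful $p$-adic character $\theta$ of $\Gal(K'/K)$ and put $\cO=\Z_p[\theta]$, which is unramified over $\Z_p$. Let $\tau\in G_F$ be a complex conjugation.

Let $\Delta$ be the closed second derived subgroup of $G_{K'k'}$. By Serre's open image theorem, it acts on each $T_pE_i$ through an open subgroup of $\mathrm{SL}_2(\Z_p)$. So the elements $g\in\Delta$ for which $\tau g$ has trace $0$ on $T_pE_i$ form a nowhere dense set. Fix $g_0\in\Delta$ and $m\ge 1$ such that $\tau g_0$ has non-zero trace on both $E_i[p^m]$. For an integer $M>n$ put
\[
\Omega=K'k'\big(E_1[p^m],E_2[p^m],\mu_{p^M},(\cO_K[1/S']^\times)^{1/p^M}\big).
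\]

\begin{definition}
A \emph{Kolyvagin prime} is a prime $\q$ of $F$, unramified in $\Omega$, not above $S'$ and outside the finite set of Lemma~\ref{lem:setup} (d), together with an extension to $\overline k$ whose Frobenius in $\Gal(\Omega/F)$ is $\tau g_0$.
\end{definition}

Such a prime is inert in $K$, and $p^m\nmid a_\q(E_i)$. The element $g_0$ is trivial on metabelian extensions of $K'k'$. Therefore $N\q\equiv-1\bmod p^M$, the prime $\q\cO_K$ splits completely in $K'k'$, and all $S'$-units of $K$ are $p^M$-th powers modulo $\q$.

By class field theory and Lemma~\ref{lem:setup} (a), a surjection $(\cO_K/\q)^\times\to\Z/p^M$ thus defines a character $\chi_\q:G_K\to\Z/p^M$. It is totally ramified at $\q$, unramified elsewhere, and locally trivial above $S'$. It is trivial on the ideles of $F$, because $(\cO_F/\q)^\times$ consists of $(N\q+1)$-th powers. Hence it is a ring class character, and it is locally trivial at every other Kolyvagin prime.

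For a non-empty finite set $Q$ of Kolyvagin primes, let $K_j/K$ be the extension of degree $p^j$ cut out by $\sum_{\q\in Q}\chi_\q\bmod p^j$, for $0\le j\le M$. Let $\gamma$ generate $\Gal(K_M/K)$, and put $x=\gamma-1$ and
\[
Y_{i,j}^\pm=\big(E_i(K'K_j)\otimes\cO(\theta^{\pm1})\big)^{\Gal(K'K_j/K_j)} .
\]
These $\cO$-modules are free, since $E_i$ has no $p$-torsion in an abelian extension of $K$.

\begin{lemma}\label{lem:block}
Given $N$, the following holds for all large $M$. For each non-empty $Q$ with $|Q|\le N$, there are integers $j$ and $D_0\ge1$ with $n\le j\le M$ and $5nD_0<p^{j-n+1}$ such that
\[
x^{p^j-D_0}\,Y_{i,j}^\pm\not\subset p\,Y_{i,j}^\pm\qquad(i=1,2).
\]
\end{lemma}
\begin{proof}
As $\tau$ exchanges the two signs, we treat only $+$. Lemma~\ref{lem:setup} (d) gives trace-compatible elements $y_{i,j}\in Y_{i,j}^+$. Let $p^{t_{i,j}}$ be the exact power of $p$ dividing $y_{i,j}$. By Lemma~\ref{lem:setup} (c) and $p^m\nmid a_\q(E_i)$, the number $t_{i,0}$ is at most a constant $C$ independent of $M$ and $Q$. Moreover $t_{i,j}$ does not increase with $j$. So if $M\ge4n(2C+1)$, there are $j'$ and $j=j'+4n\le M$ with $t_{i,j'}=t_{i,j}$ for both $i$.

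The trace of $y_{i,j}/p^{t_{i,j}}$ to level $j'$ is then not divisible by $p$ in $Y_{i,j'}^+$. It is not divisible by $p$ in $Y_{i,j}^+$ either, since $Y_{i,j'}^+$ is saturated there. This trace operator is congruent to $x^{p^j-p^{j'}}$ modulo $p$. Take $D_0=p^{j'}$, and note that $5n<p^{3n+1}$.
\end{proof}

\section{Selmer groups}\label{sec:Sel}

Put $A=\cO/p^n$, $\F=\cO/p$ and $W_i^\pm=E_i[p^n]\otimes\cO(\theta^{\pm1})$. We omit the sign $+$. The bases of Lemma~\ref{lem:alg} identify each $W_i$ with $A^2$, and multiplication by $p^{n-e}$ defines a $G_K$-map $\pi:W_1\to W_2$. The local cohomology of these modules vanishes above $\lambda$, where an inertia element acts by a scalar $\not\equiv1\bmod p$. We ignore these places from now on.

For a place $w$ of $F$ write $K_w=K\otimes_FF_w$. Conjugation $c\mapsto c^\tau$ exchanges the cohomology of $W_i^+$ and $W_i^-$. The Weil pairing and local duality give a perfect symmetric $A$-bilinear pairing
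\[
[c,c']_w=\inv(c\cup c'^\tau)\quad\text{on }H^1(K_w,W_i).
\]
Global classes satisfy the \emph{reciprocity law} $\sum_w[c,c']_w=0$. Let $K_S$ be the product of the $K_w$ above $S$, with pairing $[\ ,\ ]_S$ and localization map $\loc$. Let $H_i^\pm\subset H^1(K_S,W_i^\pm)$ consist of the classes which lie in the Kummer image over $K'$. Then $H_i$ is its own orthogonal complement.

At a Kolyvagin prime the Galois action is trivial, so $H^1(K_\q,W_i)=\Hom(K_\q^\times,A^2)$. Let $f_\q(c)\in A^2$ be the value of $c$ on a uniformizer of $F_\q$. Call $c$ \emph{transverse} if $f_\q(c)=0$. Equivalently, $c$ factors through $\chi_\q\bmod p^n$. The unramified and the transverse classes form complementary isotropic submodules. (For $p=2$, note that $\chi_\q\cup\chi_\q$ is killed by $2$ and $M>n$.) Hence there is a map $\partial_\q$ onto $A^2$, whose kernel consists of the unramified classes, with
\begin{equation}\label{eq:pair}
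[c,c']_\q=\partial_\q c\cdot f_\q c'+\partial_\q c'\cdot f_\q c .
\end{equation}

Put $\cH_i=H^1(K,W_i)$. For a finite set $Q$ of Kolyvagin primes, let $\Sel_i(Q)\subset\cH_i$ consist of the classes which lie in $H_i$ at $S$, are transverse at $Q$, and are unramified elsewhere. Put $s_i(Q)=\dim_\F\Sel_i(Q)[p]$. The integer $N=24+\max_is_i(\emptyset)$ does not depend on $M$, and we fix $M$ so that Lemma~\ref{lem:block} holds for it. Call $Q$ \emph{small} if
\[
Q\ne\emptyset\quad\text{and}\quad|Q|+\tfrac12\max_is_i(Q)\le N .
\]
Lemma~\ref{lem:Cheb} below places $\cH_1$ and $\cH_2$ in a common module. The goal of this section is the following statement.

\begin{proposition}\label{prop:key}
$\mathrm{(i)}$ Let $d_i\in H_i$ satisfy $[\pi d_1,d_2]_S=0$. There are a set $Q$ of six Kolyvagin primes and classes $\kappa_i\in\Sel_i(Q)$ of order $p^n$ with $\loc\kappa_i=d_i$.

\sn
$\mathrm{(ii)}$ Let $|Q|\le8$, and let $\kappa_i\in\Sel_i(Q)$ satisfy
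\begin{equation}\label{eq:sep}
p^{n-1}\kappa_1\notin\Sel_2(Q),\qquad p^{n-1}\kappa_2\notin\Sel_1(Q).
\end{equation}
By adding primes at which $\kappa_1$ and $\kappa_2$ are locally trivial, we can enlarge $Q$ to a small set with $s_1=s_2=1$.
\end{proposition}

\begin{lemma}\label{lem:Cheb}
$\mathrm{(i)}$ Restriction embeds $\cH_1$ and $\cH_2$ in $\Hom(G_\Omega,A^2)$, with $\cH_1\cap\cH_2=\cH_1[p^e]=\cH_2[p^e]$.

\sn
$\mathrm{(ii)}$ Let $C_i\subset\cH_i$ be finite submodules and $u:C_1+C_2\to A^2$ a linear map. There are infinitely many Kolyvagin primes $\q$ at which $C_1$ and $C_2$ are unramified and $f_\q=u$ on both.

\sn
$\mathrm{(iii)}$ Let $0\to E_2[p^n]\to\wt E\to E_1[p^n]\to0$ be an extension of $(\Z/p^n)[\Gal(k'/k)]$-modules, and put $\wt W=\wt E\otimes\cO(\theta)$. Suppose that some element of the group ring kills both $E_i[p^n]$ but not $\wt E$. Let $\wt c\in H^1(K,\wt W)$ lift a class $c\in C_1$ of order $p^n$ with $u(c)=0$. Then in $\mathrm{(ii)}$ we can also require that $f_\q(\wt c)\in W_2=A^2$ has non-zero first coordinate.
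\end{lemma}
\begin{proof}
(i) By the ramification at $\lambda$, we have $\Gal(\Omega/K)=\langle\sigma\rangle\times\Gal(\Omega/K')$, where $\sigma$ is an inertia element acting on $W_i^\pm$ by $\theta(\sigma)^{\pm1}$. So $W_i$ has no cohomology over $\Gal(\Omega/K)$, and $\cH_i$ is the module of equivariant maps $\mathcal G\to W_i$, where $\mathcal G=G_\Omega^{\mathrm{ab}}/p^n$. The second factor maps onto $\Gal(k'/k)$. Thus $\Z_p[\Gal(\Omega/K)]$ acts on $W_1\oplus W_2$ through the full ring $\mathcal R\otimes\cO$. The element $(p^e,0)$ shows that $p^e$ kills $\cH_1\cap\cH_2$. The converse inclusions follow from $W_1[p^e]=W_2[p^e]$.

\sn
(ii) Put $C=C_1+C_2$. As $\mathcal R$ contains the diagonal, the image of the evaluation map $\mathcal G\to\Hom_A(C,A^2)$ is stable under $M_2(A)$. So it equals $J\oplus J$ for a submodule $J\subset\Hom_A(C,A)$. No non-zero element of $C$ is killed by all of $J$, and $A$ is self-injective. Hence evaluation is onto.

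Since $p$ has odd order modulo $[K':K]$, the characters $\theta$ and $\theta^{-1}$ are not conjugate over $\Q_p$. So there is an idempotent $\varepsilon\in\Z_p[\sigma]$ with $\theta(\varepsilon)=1$ and $\theta^{-1}(\varepsilon)=0$. Choose $g\in G_\Omega$ with image in $\varepsilon\mathcal G$ and $c(g)=u(c)$ for all $c\in C$. Then $c^\tau(g)=0$ for $c\in C_i$. By Chebotarev's theorem, choose $\q$ with Frobenius $\tau g_0g$ in a sufficiently large finite extension. Cocycles restrict to homomorphisms on $G_{K'k'}$ and so vanish on $\Delta$. Therefore
\[
f_\q(c)=c\big((\tau g_0g)^2\big)=c(\tau g\tau)+c(g)=u(c).
\]

\sn
(iii) The same calculation gives $f_\q(\wt c)=\wt c(g)$. The elements of the group ring killing both $E_i[p^n]$ act on $\wt E$ through a non-zero two-sided ideal of $\Hom(E_1[p^n],E_2[p^n])=M_2(\Z/p^n)$. So one of them, say $\mathbf r$, acts as $p^{n-1}$. Take $g'\in\varepsilon\mathcal G$ with $c(g')=(1,0)$. Adding $\mathbf rg'$ to $g$ preserves the values on $C$ and changes $\wt c(g)$ by $(p^{n-1},0)$. One of the two choices works.
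\end{proof}

\begin{lemma}\label{lem:change}
If $\q\notin Q$ and $f_\q$ has rank $t$ on $\Sel_i(Q)[p]$, then
\[
s_i(Q)-t\le s_i(Q\cup\{\q\})\le s_i(Q)+2-2t.
\]
In particular, every non-empty set of at most $12$ Kolyvagin primes is small.
\end{lemma}
\begin{proof}
The group $\Sel_i(Q)[p]$ is the Selmer group of $W_i[p]$ defined by the same conditions. Its subgroup $\Ker f_\q$ is also the kernel of $\partial_\q$ on $\Sel_i(Q\cup\{\q\})[p]$. By the reciprocity law for $W_i[p]$, the image of $\partial_\q$ is orthogonal to that of $f_\q$, so it has dimension at most $2-t$.
\end{proof}

Let $Q$ be non-empty with $|Q|\le N$, and take $j$ and $D_0$ from Lemma~\ref{lem:block}. Put
\[
D=nD_0,\qquad\Gamma=\Gal(K_j/K),\qquad R=A[\Gamma],\qquad N_\Gamma=\sum_{g\in\Gamma}g.
\]
The ring $R$ is local and self-injective. As $p^n$ divides $\binom{p^j}{a}$ for $0<a<p^{j-n+1}$,
\begin{equation}\label{eq:R}
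A[x]/(x^{5D})\text{ is a quotient of }R,\qquad N_\Gamma\in x^{5D}R.
\end{equation}

Let $\cS_i^{\pm,\mathrm{ur}}\subset H^1(K_j,W_i^\pm)$ consist of the classes which satisfy the Kummer condition above $S$ and are unramified elsewhere. It contains $Y_{i,j}^\pm/p^n$, whose elements we call \emph{points}. Let $\cS_i^\pm$ be the submodule of classes that are locally trivial above $Q$. The group $\Gamma$ is the inertia group at each prime of $Q$, so it acts trivially on the unramified local cohomology there. Hence
\begin{equation}\label{eq:ur}
x\,\cS_i^{\pm,\mathrm{ur}}\subset\cS_i^\pm .
\end{equation}
Since $H^0(K_j,W_i)=0$ and the places above $S$ split in $K_j/K$, restriction identifies $\Sel_i(Q)$ with $(\cS_i)^\Gamma$.

\begin{lemma}\label{lem:force}
Let $Q$ be small.

\sn
$\mathrm{(i)}$ The integer $s_i(Q)$ is odd.

\sn
$\mathrm{(ii)}$ Suppose that $s_i(Q)=1$ and that $\kappa\in\Sel_i(Q)$ has order $p^n$. There is an $R$-linear injection $\iota:\cS_i\to R$ with $\iota(\kappa)=N_\Gamma$, and $x^D$ is the image of a point. The same holds for $\kappa^\tau$ and $\cS_i^-$.
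\end{lemma}
\begin{proof}
By Lemma~\ref{lem:block} and \eqref{eq:ur}, for every non-empty $Q$ with $|Q|\le N$ there is a point $y\in\cS_i^\pm$ with
\begin{equation}\label{eq:y}
p^{n-1}x^{p^j-D_0-1}y\ne0.
\end{equation}
Thus the socle $\Sel_i(Q)[p]$ of $\cS_i$ is non-zero for all such $Q$.

(i) Suppose that $s_i(Q)$ is even. By Lemmas~\ref{lem:Cheb} and~\ref{lem:change}, we can add $s_i(Q)/2$ primes, each with $t=2$, and reach $s_i=0$. The resulting set has at most $N$ elements, a contradiction.

(ii) The map $A\kappa\to R$, $\kappa\mapsto N_\Gamma$, extends to $\cS_i$ because $R$ is self-injective. The extension $\iota$ is injective on the socle, hence injective. By \eqref{eq:y} we have $\iota(y)\notin(p,x^{D_0+1})$. So $x^{D_0}\in(p,\iota(y))$, and taking $n$-th powers gives $x^D\in R\,\iota(y)$.
\end{proof}

We shall use Poitou--Tate duality (\cite{Mil06}, Chap.~I, Thm.~4.10) in the following form. Let $\Sigma$ be a finite set of places containing those above $S$, and let $C_i\subset\cH_i$ be the finite module of classes unramified outside $\Sigma$. Take local classes $z=(z_w)_{w\in\Sigma}$, a Kolyvagin prime $\q\notin\Sigma$ and $s\in A^2$. If
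\begin{equation}\label{eq:PT}
\sum_{w\in\Sigma}[z_w,c]_w+s\cdot f_\q c=0\qquad\text{for all }c\in C_i,
\end{equation}
then there is a class in $\cH_i$, unramified outside $\Sigma\cup\{\q\}$, with components $z$ and with $\partial_\q=s$. We cannot prescribe the value of $f_\q$ on this class. The next lemma gets around that.

\begin{lemma}\label{lem:null}
Let $\Sigma$ and $C_1,C_2$ be as above, and let $i\in\{1,2\}$. There are Kolyvagin primes $\q,\q'\notin\Sigma$ at which $C_1$ and $C_2$ are locally trivial, and a class $\nu\in\cH_i$ as follows. It is locally trivial on $\Sigma$, unramified outside $\{\q,\q'\}$, and transverse at $\q$ and $\q'$, with $\partial_\q\nu=\partial_{\q'}\nu=(1,0)$.

In the situation of Lemma~\ref{lem:Cheb} $\mathrm{(iii)}$, we can also require that $f_\q(\wt c)=f_{\q'}(\wt c)$ and that this vector has non-zero first coordinate.
\end{lemma}
\begin{proof}
We choose primes $\q_1,\q_2,\dots$ inductively, each with $f_{\q_a}=0$ on $C_1$ and $C_2$. By \eqref{eq:PT} there is a linear map $\eta_a:A^2\to\cH_i$ whose values are trivial on $\Sigma$ and unramified outside $\q_a$, with $\partial_{\q_a}\eta_a(s)=s$. Write $f_{\q_a}\eta_a(s)=B_as$. The reciprocity law and \eqref{eq:pair} give ${}^tB_a=-B_a$.

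The modules $C_1+C_2$ and $\eta_a(A^2)$, for $a<b$, form a direct sum, as their ramification shows. So when choosing $\q_b$ we can require $f_{\q_b}\eta_a(s)=-B_as$ for all $a<b$. The reciprocity law for $\eta_a(t)$ and $\eta_b(s)$ then gives
\[
t\cdot f_{\q_a}\eta_b(s)=-s\cdot f_{\q_b}\eta_a(t)=s\cdot B_at=-t\cdot B_as .
\]
Thus $f_{\q_a}\eta_b(s)=-B_as$. Choose $a<b$ with $B_a=B_b$. Then $\nu=\eta_a(1,0)+\eta_b(1,0)$ is transverse at $\q_a$ and $\q_b$. For the last assertion, apply Lemma~\ref{lem:Cheb} (iii) at each step and include $f_{\q_a}(\wt c)$ in the pigeonhole argument.
\end{proof}

\begin{proof}[Proof of Prop.~\ref{prop:key}]
(i) Starting from $Q=\emptyset$, we construct $\kappa_1$ and then $\kappa_2$, using three primes for each. Put $\kappa=0$ if $i=1$, and $\kappa=\kappa_1$ if $i=2$. First add to $Q$ the two primes given by Lemma~\ref{lem:null} for $\Sigma=S\cup Q$. This preserves the old Selmer classes and gives $\nu\in\Sel_i(Q)$ with $\loc\nu=0$ and $A\nu\cap A\kappa=0$.

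Now let $C_i$ be the module of classes unramified outside $S\cup Q$. There are linear forms $u',u''$ on $C_i+A\kappa$ with
\[
u'=-[d_i,\loc(\cdot)]_S\ \text{ on }C_i,\qquad u''(\nu)=1,\qquad u'(\kappa)=u''(\kappa)=0.
\]
Indeed, for $i=2$ Lemma~\ref{lem:Cheb} (i) gives $A\kappa_1\cap C_2=A\,\pi\kappa_1$, and $[d_2,\pi d_1]_S=0$ by hypothesis. Choose $\q$ with $f_\q=(u',u'')$. By \eqref{eq:PT} there is a class, unramified outside $S\cup\{\q\}$, with component $d_i$ at $S$, trivial at $Q$, and with $\partial_\q=(1,0)$. Since $f_\q\nu=(0,1)$, subtracting a multiple of $\nu$ gives a class $\kappa_i$ with $f_\q\kappa_i=(t,0)$ for some $t\in A$. It has order $p^n$, and it remains to show that $t=0$.

The reciprocity law for $\kappa_i$ with itself gives $2t=0$, which settles the case of odd $p$. Let $p=2$, so that $n=1$. The form $u'$ vanishes on $\Sel_i(Q)$, so $f_\q$ has rank $1$ there. By Lemmas~\ref{lem:change} and~\ref{lem:force} (i), adding $\q$ does not change $s_i$. Hence some $c\in\Sel_i(Q\cup\{\q\})$ has $\partial_\q c\ne0$. The reciprocity law for $c$ with $\nu$ and with $\kappa_i$ shows that $\partial_\q c$ is orthogonal to $(0,1)$ and $(t,0)$. Thus $t=0$.

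\sn
(ii) Apply Lemma~\ref{lem:null} once for each $i$. Now $Q$ is small and $s_i(Q)\ge3$. Put $\bar\kappa_i=p^{n-1}\kappa_i$. Let $V_i$ be the image of $\Sel_i(Q)[p]$ in
\[
\big(\Sel_1(Q)[p]+\Sel_2(Q)[p]\big)\big/\big(\F\bar\kappa_1+\F\bar\kappa_2\big).
\]
By \eqref{eq:sep}, $\dim V_i=s_i(Q)-1$, which is even and positive.

Choose a linear form $u'$ on this quotient as follows. If the two dimensions are equal, take it non-zero on both $V_i$. Otherwise take it zero on the smaller space and non-zero on the larger. Then choose $u''$ non-zero on both spaces $V_i\cap\Ker u'$. These choices are possible because a vector space is not the union of two proper subspaces.

By \eqref{eq:sep}, the module $A\kappa_1+A\kappa_2$ is free of rank $2$. So $(u',u'')$, viewed as a map to $p^{n-1}A^2$, extends to a linear map $u$ on $\Sel_1(Q)+\Sel_2(Q)$ which kills $\kappa_1$ and $\kappa_2$. Add a prime $\q$ with $f_\q=u$. By Lemma~\ref{lem:change}, $\max_is_i$ drops by $2$, so the new set is small. If $s_1=s_2$, both drop by $2$. Otherwise the smaller one is unchanged, by Lemma~\ref{lem:force} (i). Condition \eqref{eq:sep} persists, and repeating this step leads to $s_1=s_2=1$.
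\end{proof}

\section{The local-global principle for elliptic curves}\label{sec:main}

We prove the results for the Mackey product. Since $\cM(k_v)^\wedge$ maps onto $K(k_v;E_1,\dots,E_r)^\wedge$, the assertions on Somekawa $K$-groups follow. By Lemma~\ref{lem:local}, only the places of $S$ contribute. Until Proposition~\ref{prop:three} we take $r=2$.

\begin{theorem}\label{thm:WA}
The sequence $\cM(k)^\wedge\to\bigoplus_{v\in S}\cM(k_v)^\wedge\stackrel{\rho}{\to}\Z/p^e$ is exact.
\end{theorem}
\begin{proof}
Put $n=e+1$. Let $\psi:\bigoplus_{v\in S}\cM(k_v)\to\Z/p^n$ vanish on global symbols, and let $\rho(z)=0$. By Lemma~\ref{lem:Nak} it is enough to show $\psi(z)=0$. By Lemma~\ref{lem:local} we may assume that $z=\sum_\alpha\{a_\alpha,b_\alpha\}_{L_\alpha}$ with each $L_\alpha$ even.

If $e>0$, then $p$ is odd, and the field $L$ of (A2) lies above $S$. We may replace $L$ by its unramified quadratic extension, since the norm is onto on the Kummer images. These images have the same order, so neither contains the other. Choose $a_*\in E_1(L)$ and $b_*\in E_2(L)$, each with Kummer class modulo $p$ outside the image of the other curve. Add the zero terms $\{a_*,0\}_L$ and $\{0,b_*\}_L$ to the expression for $z$.

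Apply Sections~\ref{sec:H} and~\ref{sec:Sel} to the fields $L_\alpha$ and $k'=k(E_1[p^n],E_2[p^n])$. The character $\theta$ is trivial at $w_\alpha$. So we can define $d_1\in H_1$ and $d_2\in H_2$ by requiring that $d_1$ and $d_2^\tau$ have components $\delta a_\alpha$ and $\delta b_\alpha$ at $w_\alpha$, and vanish elsewhere. Then $\rho(z)=0$ says that $[\pi d_1,d_2]_S=0$. Proposition~\ref{prop:key} (i) gives classes $\kappa_i$. They satisfy \eqref{eq:sep}, by Lemma~\ref{lem:Cheb} (i) if $e=0$ and by the choice of $a_*,b_*$ otherwise. So by Proposition~\ref{prop:key} (ii) we may assume that $Q$ is small and $s_1(Q)=s_2(Q)=1$.

Summing $\psi$ of the local symbols over the places of $K'$ above $S$ gives an $A$-bilinear map $\beta:H_1^+\times H_2^-\to A$. It satisfies
\begin{equation}\label{eq:beta}
\beta(d_1,d_2^\tau)=[K':K]\,\psi(z).
\end{equation}
The places above $S$ split in $K_j/K$. Choosing one place of $K_j$ above each, we obtain $R$-linear maps
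\[
\Loc:\cS_i^\pm\to H_i^\pm[\Gamma],\qquad c\mapsto\sum_{g\in\Gamma}\loc(g^{-1}c)\,g.
\]
Let a bar denote the involution $g\mapsto g^{-1}$. For points $y_1\in\cS_1^+$ and $y_2\in\cS_2^-$ we have
\begin{equation}\label{eq:vanish}
\beta\big(\Loc y_1,\overline{\Loc y_2}\big)=0\quad\text{in }R .
\end{equation}
Indeed, its coefficients are the values of $\psi$ on $\{gy_1,y_2\}_{K'K_j/k}$, which are $\cO$-linear combinations of global symbols.

Take $\iota_1:\cS_1^+\to R$ and $\iota_2:\cS_2^-\to R$ as in Lemma~\ref{lem:force} (ii), and points $y_i$ with $\iota_i(y_i)=x^D$. Embed $H_1$ in a finite free $A$-module $I$. The $R$-module $I[\Gamma]$ is injective, so there is $\mathbf z\in I[\Gamma]$ with $\Loc(c)=\iota_1(c)\mathbf z$ for all $c\in\cS_1^+$. Taking $c=\kappa_1$ gives $N_\Gamma\mathbf z=N_\Gamma d_1$, that is, $\mathbf z\equiv d_1\bmod x$. The same argument applies to $\cS_2^-$. Thus in the modules $H_i^\pm[x]/(x^{5D})$ we have
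\[
\Loc y_1=d_1x^D+(\text{higher terms}),\qquad\Loc y_2=d_2^\tau x^D+(\text{higher terms}).
\]
By \eqref{eq:R} we may read off the coefficient of $x^{2D}$ in \eqref{eq:vanish}. It equals $(-1)^D\beta(d_1,d_2^\tau)$. Since $p\nmid[K':K]$, \eqref{eq:beta} gives $\psi(z)=0$.
\end{proof}

The next result contains Theorem~\ref{thm:main} (iii).

\begin{theorem}\label{thm:image}
Let $p$ be odd. Put $\cA=H^2(U,T)\oplus\bigoplus_{v\in S}\cM(k_v)^\wedge$. Let $\cZ\subset\cA$ consist of the pairs whose two components have the same image in $\bigoplus_{v\in S}H^2(k_v,T)$. Then $\cM(k)^\wedge\to\cZ$ is surjective.
\end{theorem}
\begin{proof}
The quotient $\cA/\cZ$ is finitely generated over $\Z_p$. By Lemma~\ref{lem:Nak}, it suffices to show that a homomorphism $\Psi:\cA\to\Z/p^n$, with $n>e$, vanishes on $\cZ$ if it vanishes on global symbols. We have $H^2(U,T)/p^n=H^2(U,T/p^n)$. By Artin--Verdier duality (\cite{Mil06}, Chap.~II, Sect.~3), $\Psi=(\xi,\psi)$ with $\psi$ a character of the local groups and
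\[
\xi\in H^1_c\big(U,\Hom(E_1[p^n],E_2[p^n])\big).
\]
Thus $\xi$ is an extension $0\to E_2[p^n]\to\wt E\to E_1[p^n]\to0$ over $U$, with splittings over the fields $k_v$, $v\in S$.

Suppose first that $\Z_p[G_k]$ acts on $\wt E$ through $\mathcal R$. We have $\mathcal R=M_2(B)$ with $B=\Z_p[t]/(t(t-p^e))$, where $t$ acts as $0$ on $T_pE_1$ and as $p^e$ on $T_pE_2$. The periodic free resolution of $B/t$ gives
\[
\operatorname{Ext}^1_{\mathcal R}(T_pE_1,E_2[p^\infty])=(\Q_p/\Z_p)/p^e=0 .
\]
So $\xi$ maps to zero in $H^1(U,\Hom(T_pE_1,E_2[p^\infty]))$. Hence the character $\xi$ of $H^2(U,T)$ is a sum of characters of the groups $H^2(k_v,T)$. On $\cZ$, therefore, $\Psi$ is a character of finite order of the second component. That component lies in $\Ker\rho$, and Theorem~\ref{thm:WA} shows that $\Psi(\cZ)=0$.

Otherwise $\wt E$ satisfies the hypothesis of Lemma~\ref{lem:Cheb} (iii) with $k'=k(\wt E)$, and we derive a contradiction. Use the construction in the previous proof with this $k'$ and this $n$, and with $z=0$. Identify $H^1(K_S,\wt W)$ with $H^1(K_S,W_2)\oplus H^1(K_S,W_1)$ by the splittings, and put
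\[
\wt H=\{(a',a): a\in H_1,\ \inv(a'\cup b)+\beta(a,b)=0\text{ for all }b\in H_2^-\}.
\]
This is an extension of $H_1$ by $H_2$. Call a class for $\wt W$ \emph{good} if it lies in $\wt H$ at $S$, is transverse at $Q$, and is unramified elsewhere.

\sn
\textit{Step 1: if $Q$ is small with $s_1=s_2=1$ and the $\kappa_i\in\Sel_i(Q)$ have order $p^n$, then $\kappa_1$ has a good lift.}
Let $U'$ be the normalization of $U$ in $K'K_j$. Below we take the $\theta^{\pm1}$-parts of its cohomology. The cup product on $U'$ and the local symbols extend $\Psi$ to a $\Gamma$-invariant pairing $\cS_1^{+,\mathrm{ur}}\times\cS_2^{-,\mathrm{ur}}\to A$, which vanishes on pairs of points. By \eqref{eq:ur} and Lemma~\ref{lem:force} (ii), $x^{D+1}\cS_2^{-,\mathrm{ur}}$ consists of points. Hence $a=x^{D+1}y_1$ is orthogonal to $\cS_2^{-,\mathrm{ur}}$, where $y_1$ is the point with $\iota_1(y_1)=x^D$.

Consider the exact sequence
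\[
H^1(U',E_2[p^n])\to\bigoplus_{w\mid S}H^1((K'K_j)_w,E_2[p^n])\stackrel{\partial}{\to}H^2_c(U',E_2[p^n])\to H^2(U',E_2[p^n]).
\]
By duality, the orthogonality of $a$ means that $\xi\cup a=\partial a'$ for some $a'$ with $(a',\Loc a)\in\wt H[\Gamma]$. The image of $\xi\cup a$ in the last group is the obstruction to lifting $a$ to $\wt E$, so $a$ lifts. For any lift, $\xi\cup a$ is the image under $\partial$ of its local $W_2$-components. (We choose the sign of the correspondence between $\xi$ and $\wt E$ so that this holds.) So we can correct the lift by a global class to make these components equal to $a'$. Multiplying it by $x$ makes it locally trivial above $Q$.

Let $\wt\cS\subset H^1(K_j,\wt W)$ consist of the classes which lie in $\wt H[\Gamma]$ above $S$, are trivial above $Q$, and are unramified elsewhere. There is an exact sequence $0\to\cS_2^+\to\wt\cS\to\cS_1^+$. Extend the injection $\cS_2^+\to R$ of Lemma~\ref{lem:force} (ii) to $\wt\cS$. Together with $\iota_1$, this embeds $\wt\cS$ in $R\oplus R$. The image contains $(0,x^D)$, and it contains an element $(x^{2D+2},*)$ by the previous paragraph. So it contains $(x^{3D+2},0)$, and hence $(N_\Gamma,0)$ by \eqref{eq:R}. This element is $\Gamma$-invariant and descends to a good lift of $\kappa_1$.

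\sn
\textit{Step 2: the classes can be chosen so that there is no good lift.}
Take $Q,\kappa_1,\kappa_2$ from Proposition~\ref{prop:key} (i). The class $\kappa_1$ has a good local lift $\wt\kappa_w$ at every place. By Lemma~\ref{lem:Cheb} (ii), no non-zero class in $H^1(K,W_2^\pm)$ is everywhere locally trivial. By duality the same is true for $H^2(K,W_2)$. So $\kappa_1$ has some global lift $\wt c\in H^1(K,\wt W)$. For $c\in\Sel_2(Q)$ put
\[
\omega(c)=\sum_w[\wt c-\wt\kappa_w,c]_w ,
\]
where each difference is regarded as a class for $W_2$. The local conditions for $W_2$ are isotropic, so $\omega$ does not depend on the good local lifts. By the reciprocity law, $\omega=0$ if $\kappa_1$ has a good global lift. Moreover $\omega(c)$ is unchanged when we add primes at which $\kappa_1$ and $c$ are locally trivial.

Apply Lemma~\ref{lem:null} with $i=2$, including its last assertion. Take $\Sigma$ containing $S$, $Q$ and the places where $\wt c$ ramifies. After adding the two primes to $Q$ we have
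\[
\omega(\nu)=2\,(1,0)\cdot f_\q(\wt c)\ne0 .
\]
Replacing $\kappa_2$ by $\kappa_2+\nu$ if necessary, we get $\omega(\kappa_2)\ne0$. Now $|Q|=8$, and Proposition~\ref{prop:key} (ii) leads to a contradiction with Step~1.
\end{proof}

\begin{proposition}\label{prop:three}
For $r\ge3$ and arbitrary $E_3,\dots,E_r$, the map $\cM(k)^\wedge\to\bigoplus_{v\in S}\cM(k_v)^\wedge$ is surjective.
\end{proposition}
\begin{proof}
It suffices to realize, modulo $p$, one symbol $\{a_1,\dots,a_r\}_{L/k_v}$ at one place $v$ and zero at the others. By Lemma~\ref{lem:fields}, choose $F/k$, two places $w,w'$ with completion $L$, and $c\in E_r(F)$ with $c\equiv a_r$ at $w$ and $c\equiv0$ at $w'$ modulo $p$. We also take $F$ linearly disjoint from $k_0(E_1[p^{e+1}],E_2[p^{e+1}])$ and, if $e>0$, with the field of (A2) among its completions. Then $(E_1,E_2)$ is admissible over $F$, with the same $e$.

Consider the local element over $F$ equal to $\{a_1,\dots,a_{r-1}\}$ at $w$, to its negative at $w'$, and to zero elsewhere. If $r=3$, it lies in $\Ker\rho$. So by Theorem~\ref{thm:WA} or by induction on $r$, it is congruent modulo $p$ to a global element $z$. The norm from $F$ to $k$ of $\{z,c\}$ has the required localizations.
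\end{proof}

\begin{proof}[Proof of Cor.~\ref{cor:Chow}]
(i) Use \eqref{eq:RS} to decompose an adelic class orthogonal to $\Br(X)$. Its components with $|I|=2$ lie in $\Ker\rho$, since $\rho$ is given by a Brauer class. So all components with $|I|\ge2$ are global, by Theorem~\ref{thm:main}. The degree is global by class field theory. For $|I|=1$, push forward to $E_i$ and use the known case (a) of Section~\ref{sec:K}.

(ii) Let $\varphi:\wt X\to Y$ be the double cover of the Kummer surface by the blow-up of $X=E_1\times E_2$ along $X[2]$. Let $z$ be an adelic class orthogonal to $\Br(Y)$. Then $\varphi^*z$ is orthogonal to $\Br(\wt X)=\Br(X)$ and invariant under $-1$. As $p$ is odd, its components with $|I|=1$ vanish. So $\varphi^*z$ is global by the proof of (i), and so is $z=\frac12\varphi_*\varphi^*z$.
\end{proof}

\begin{proof}[Proof of Cor.~\ref{cor:Q}]
The Tate--Shafarevich groups are finite by the theorem of Gross--Zagier and Kolyvagin \cite{Kol90}. It remains to check that each pair is admissible at each $p$. Semistable curves over $\Q$ have no complex multiplication, so (A1) holds. For odd $p$, complex conjugation shows that the irreducible module $E_i[p]$ is absolutely irreducible. Some prime other than $p$ is a pole of exactly one of the two $j$-invariants, so (A2) holds. For $p=2$, a cyclic cubic $2$-division field, or an isomorphism $E_i[2]\simeq E_j[2]$, would give a cubic field unramified outside $2$. There is no such field. The rest of (A3) is assumed.
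\end{proof}

\begin{remark}
The local groups in Theorem~\ref{thm:main} need not vanish. Suppose that, at a place $v\nmid p$, the curve $E_1$ is a Tate curve whose parameter is a $p$-th power, and that $E_2$ has good reduction. Then the symbols $\{\varpi_v,b\}$ map onto $H^2(k_v,\mu_p\otimes E_2[p])\simeq E_2(\F_v)/p$.

We have not proved Conjecture~\ref{conj:E} for all products of elliptic curves. Pairs of isogenous curves, complex multiplication, reducible $E_i[p]$, and the remaining cases of (A1)--(A3) are left open. We also say nothing about the kernel of the localization map.
\end{remark}

\end{document}
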